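\documentclass[12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath, amsfonts, amssymb, amsthm, enumitem}
\usepackage{hyperref}
\usepackage[left=2cm,right=2cm,top=2cm,bottom=2cm]{geometry}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\var}{var}

\title{Strict entropy inequality for dispersing billiards in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

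\begin{abstract}
We show that the Liouville measure of a dispersing billiard on a torus never has maximal entropy, either for the collision map or for the flow.
\end{abstract}

\section{Introduction}

Take a lattice $\cL\subset\R^d$, $d\ge2$, and a nonempty $\cL$-invariant family $\cB$ of pairwise disjoint compact convex bodies, finite modulo $\cL$. Assume that their boundaries are $C^3$ and have positive definite second fundamental form. The bodies are called \textbf{scatterers}, and the complement $Q\subset\R^d/\cL$ of their interiors is a \textbf{dispersing table}, or Sinai table. The table has \textbf{finite horizon} if every line in $\R^d$ meets the interior of some scatterer.

A particle moving in $Q$ with unit speed and specular reflections defines the \textbf{billiard flow} $\Psi$. Let $n(q)$ be the outer unit normal of the scatterer at $q\in\partial Q$. Passing from one reflection to the next defines the \textbf{collision map} $T$ on
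\[
M=\{(q,v): q\in\partial Q,\ |v|=1,\ \ip{v}{n(q)}\ge0\}.
\]
The flow preserves the normalized volume $m$ on $Q\times S^{d-1}$, and $T$ preserves the probability measure $\mu$ proportional to $\ip{v}{n(q)}\,dq\,dv$. We call both of them the \textbf{Liouville measure}.

A trajectory is \textbf{regular} if it has infinitely many collisions in both directions and is never tangent to a scatterer. The set $M_0\subset M$ of points with regular trajectories has full measure. Put
\[
\begin{aligned}
h_{\max}(T)&:=\sup_\nu h_\nu(T) &\quad&\text{(maximal entropy of the map)},\\
h_{\max}(\Psi)&:=\sup_\nu h_\nu(\Psi^1) &\quad&\text{(maximal entropy of the flow)},
\end{aligned}
\]
where $\nu$ runs over the invariant probability measures carried by regular trajectories. By definition,
\begin{equation}\label{ineq}
h_\mu(T)\le h_{\max}(T),\qquad h_m(\Psi^1)\le h_{\max}(\Psi).
\end{equation}
For the geodesic flow of a closed negatively curved surface, the corresponding inequality is an equality exactly when the curvature is constant \cite{Kat82}. The billiard version of this entropy rigidity problem was left open by Baladi and Demers \cite{BD20}, and was taken up by De Simoi, Leguil, Vinhage and Yang \cite{DLVY20}:

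\medskip
\textbf{Question 1:} is there a dispersing table for which one of the inequalities \eqref{ineq} is an equality?

\medskip
We answer it in the negative.

\begin{theorem}\label{main}
For every dispersing table, in any dimension $d\ge2$ and with finite or infinite horizon,
\[
h_\mu(T)<h_{\max}(T)\qquad\text{and}\qquad h_m(\Psi^1)<h_{\max}(\Psi).
\]
\end{theorem}

For the map we prove more. Record each flight of a trajectory by the pair of scatterers that it joins, taken modulo $\cL$. The resulting bi-infinite sequence of \textbf{letters} is the \textbf{itinerary}. For $\varphi\colon M_0\to\R$ and $N\ge0$, let $\var_N\varphi$ be the supremum of $|\varphi(x)-\varphi(x')|$ over all pairs whose itineraries agree at the positions $|k|<N$.

\begin{theorem}\label{potentials}
Let $Q$ be a dispersing table, and let $\varphi\colon M_0\to\R$ be a bounded Borel function with $\sum_{N\ge0}\var_N\varphi<\infty$. Then there is a $T$-invariant probability measure $\mu'$ on $M_0$ with
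\[
h_{\mu'}(T)+\int\varphi\,d\mu'>h_\mu(T)+\int\varphi\,d\mu .
\]
If the horizon is finite, this applies to every H\"older function on $M$. In that case $\mu$ is therefore not an equilibrium state of any H\"older potential.
\end{theorem}

\noindent
\textbf{Remark.} For $d=2$ the measure $\mu$ is ergodic \cite{Sin70}, so every ergodic measure of maximal entropy is singular with respect to $\mu$. Our proofs do not use ergodicity. They do use that the scatterers are disjoint and strictly convex, and we make no claim about tables with corners or about three or more hard balls.

\medskip
The closest earlier results concern planar tables.

\begin{theorem}[\cite{BD20}]\label{BD}
Let $d=2$, let the horizon be finite, and assume the sparse recurrence condition of \cite{BD20}. Then $T$ has a unique measure of maximal entropy. If this measure is $\mu$, then the positive Lyapunov exponent of every non-grazing periodic orbit equals the topological entropy of $T$.
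\end{theorem}

Existence and uniqueness were extended to all planar tables with finite horizon in \cite{CD24}, and a measure of maximal entropy for the flow was constructed, under a recurrence condition, in \cite{BCD24}. It is shown in \cite{DLVY20} that if the Liouville measure has maximal entropy, then regular periodic orbits with a homoclinic intersection have linear Birkhoff normal form. Like Theorem \ref{BD}, this is a necessary condition which can be tested on a given table. We know of no earlier argument that excludes all tables, even for $d=2$ and finite horizon. For planar tables with infinite horizon the map has infinite topological entropy \cite{Che91}, so there the interest of Theorem \ref{main} lies in the flow.

\subsection{Our approach}

Our strategy loosely parallels that of Kosenko \cite{Kos19}, who proved that Guivarc'h's entropy inequality is strict for many random walks on hyperbolic reflection groups and Fuchsian groups. Equality would force the probabilistic and the geometric weight of each group element to agree up to a bounded factor. He refutes this on one explicit family of paths, the powers of a single element. (For cocompact Fuchsian groups that problem has since been solved completely, by other methods \cite{Ben26,KT26}.)

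For billiards, a measure of maximal entropy should give comparable weights to two itineraries that differ by one collision. Our explicit family consists of the flights that miss a scatterer by a distance of about $\eps$. Such a flight has a companion which is reflected by that scatterer at an angle of order $\eps$, and
\begin{itemize}
\item the near misses have Liouville measure of order $\eps$,
\item their companions have Liouville measure $O(\eps^2)$.
\end{itemize}
In place of the rigidity theorem used in \cite{Kos19}, we turn this mismatch directly into a gain of entropy. We follow a typical trajectory and toss a coin at each suitable near miss to decide whether to replace it by its companion. The coins add entropy of order $\eps$. Since natural collisions at such small angles are much rarer than inserted ones, only $O(\eps^2\log\frac1\eps)$ of it is lost. The main work is to show that infinitely many collisions can be inserted at once without creating or destroying any others (Proposition \ref{insertion}).

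\medskip
\noindent
\textbf{Remark.} Several ingredients are classical. Raising entropy by local changes is the idea behind the Lanford--Ruelle theorem \cite{LR69}. That orbits appear in pairs at a tangency is familiar from the study of pruning \cite{Han93}. The gluing in Lemma \ref{compare} is due to Burago, Ferleger and Kononenko \cite{BFK98}. Our flux is a finite-difference form of the usual monotone quadratic form \cite{SC87,LW95}. Lemma \ref{simple} is a version of the known fact that double singularities are negligible \cite{KSS90}, and Step 1 of Proposition \ref{insertion} is modelled on the tail bound of Sinai and Chernov \cite{SC87}.

\section{Definitions}

\subsection{Billiards and entropy}

Let $\sigma>0$ be the least distance between two scatterers, and let $D$ be their largest diameter. Since the curvature is positive, there is $\kappa>0$ such that
\begin{equation}\label{convex}
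\ip{n(z)}{z-z'}\ge\kappa|z-z'|^2\qquad (B\in\cB,\ z\in\partial B,\ z'\in B).
\end{equation}
The letter $C$ denotes constants that depend only on the table.

We lift the trajectory of $x\in M_0$ to $\R^d$. It hits scatterers $B_j$ at points $q_j$ and leaves them with velocities $v_j$. Its $j$-th \textbf{flight} is the segment $[q_j,q_{j+1}]$, and we identify $x$ with its $0$-th flight.

\begin{definition}
For $x=(q,v)\in M_0$, let $\tau(x)$ be the length of the flight and put $c(x)=2\ip{v}{n(q)}$. The \textbf{clearance} $\rho(x)>0$ is the distance from the flight to the union of the scatterers other than $B_0$ and $B_1$. We also put
\[
g(x)=\min\{\rho(x),c(x),c(Tx)\},\qquad b(x)=\min\{c(x),c(Tx),1/\tau(x)\}.
\]
\end{definition}

The flow with the measure $m$ is the suspension of $(T,\mu)$ under the roof $\tau$, and $\bar\tau:=\int\tau\,d\mu$ is finite. We use two standard facts about entropy, neither of which needs ergodicity.
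\begin{enumerate}[label=(E\arabic*)]
\item (Abramov \cite{Abr59}.) A tower or a suspension flow with an integrable roof function, equipped with the normalized measure, has entropy equal to the entropy of the base divided by the integral of the roof.
\item (See \cite{Dow11}.) Let $\mathcal A$ be an invariant $\sigma$-algebra of an invertible probability preserving system, and let $P$ be a finite partition whose iterates, together with $\mathcal A$, generate. Then the entropy of the system is the entropy of the factor $\mathcal A$ plus the entropy of the process $P$ relative to $\mathcal A$. The last term is at most $H(P\mid\mathcal A)$.
\end{enumerate}

\subsection{Chains and the flux}

Let $(B_j)$ be a finite or bi-infinite sequence of scatterers with $B_j\ne B_{j+1}$.

\begin{definition}
A \textbf{chain} is a sequence of points $q_j\in B_j$. Its $j$-th segment is $[q_j,q_{j+1}]$, which has length at least $\sigma$ and unit direction $v_j$. The chain is \textbf{taut} if at every interior vertex
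\begin{equation}\label{taut}
\ip{v_j-v_{j-1}}{q_j-z}\ge0\qquad\text{for all }z\in B_j .
\end{equation}
We write $c_j=|v_j-v_{j-1}|$.
\end{definition}

Length is a convex differentiable function of the vertices, and \eqref{taut} is its first order condition. Hence a chain is taut if and only if each finite subchain is shortest among the chains with the same endpoints. By compactness, every bi-infinite sequence $(B_j)$ carries a taut chain.

If $c_j>0$, then \eqref{taut} says that $q_j\in\partial B_j$ and $v_j-v_{j-1}=c_jn(q_j)$. This is a transversal specular reflection, with $\ip{v_j}{n(q_j)}=c_j/2$. Thus a regular trajectory is a taut chain with $c_j=c(T^jx)$. Conversely, a bi-infinite taut chain is a regular trajectory if all $c_j$ are positive and, for each $j$, the $j$-th segment misses all scatterers other than $B_j$ and $B_{j+1}$.

Now let $(q_j)$ and $(q'_j)$ be two taut chains for the same sequence. Put $w_j=q'_j-q_j$ and $\delta_j=|v'_j-v_j|$.

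\begin{definition}
For points $p$ and $p'$ on the $j$-th segments of the two chains, the \textbf{flux} is
\[
F(p,p')=\ip{v'_j-v_j}{p'-p}.
\]
The fluxes arriving at and leaving the vertex $j$ are $f_j^-=\ip{v'_{j-1}-v_{j-1}}{w_j}$ and $f_j^+=\ip{v'_j-v_j}{w_j}$.
\end{definition}

The flux never decreases along the chains. Indeed, $\ip{v'_j-v_j}{v'_j}=-\ip{v'_j-v_j}{v_j}=\delta_j^2/2$, so
\begin{equation}\label{fluxflight}
\text{moving $p$ or $p'$ forward by a distance $t$ increases $F$ by $t\delta_j^2/2$.}
\end{equation}
At a vertex, \eqref{convex} gives
\begin{equation}\label{fluxvertex}
f_j^+-f_j^-=\ip{v'_j-v'_{j-1}}{q'_j-q_j}+\ip{v_j-v_{j-1}}{q_j-q'_j}\ge\kappa(c_j+c'_j)|w_j|^2 .
\end{equation}

\section{The main results}

\subsection{Chains with the same itinerary}

Put $C_0=1+2D/\sigma$ and $A=2C_0^2/\sigma$.

\begin{lemma}\label{compare}
Consider two taut chains for $(B_j)_{k\le j\le l}$ with $|w_k|,|w_l|\le r$. Then (1)--(3) hold for all $k\le j<l$, and (4) holds in the stated ranges.
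\begin{enumerate}[label=(\arabic*)]
\item If a point of $[q'_j,q'_{j+1}]$ is at distance more than $r$ from $B_j\cup B_{j+1}$, then it is within $r$ of $[q_j,q_{j+1}]$.
\item $\delta_j\le12r/\sigma$.
\item There are $p_j\in[q_j,q_{j+1}]$ and $p'_j\in[q'_j,q'_{j+1}]$ such that $|p'_j-p_j|\le C_0r$ and $p'_j$ is at distance at least $\sigma/2$ from both ends of its segment.
\item $f_j^+\le \dfrac{Ar^2}{l-j-1}$ for $k\le j\le l-2$, and $f_j^-\ge-\dfrac{Ar^2}{j-k-1}$ for $k+2\le j\le l$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take copies $E_k,\dots,E_{l-1}$ of $\R^d$, and glue $E_{j-1}$ to $E_j$ along $B_j$ for $k<j<l$. By Reshetnyak's theorem \cite[II.11.1]{BH99} the result is a CAT(0) space. Draw the $j$-th segment of each chain in $E_j$. Every path from $E_k$ to $E_{l-1}$ passes through $B_{k+1},\dots,B_{l-1}$ in this order, so both taut chains become geodesics. Parametrize them affinely by $[0,1]$. By convexity of the metric \cite[II.2.2]{BH99}, points with the same parameter are within $r$ of each other. If a point of $E_j$ is at distance more than $r$ from $B_j\cup B_{j+1}$, then the closed $r$-ball around it is a Euclidean ball that meets no other copy. This proves (1), with a correspondence of points that preserves their order.

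In (2) we may assume that $r<\sigma/3$. Take the first points of $[q'_j,q'_{j+1}]$ at distances $\sigma/3$ and $2\sigma/3$ from $B_j$. Both are at distance at least $\sigma/3$ from $B_j\cup B_{j+1}$, and they differ by $t'v'_j$ with $t'\ge\sigma/3$. The corresponding points of the other chain differ by $tv_j$ with $t\ge0$, and $|t'v'_j-tv_j|\le2r$. Hence $t'\delta_j\le4r$.

For (3), choose $p'_j$ at distance $\sigma/2$ from $B_j$. If $r<\sigma/2$, use (1). Otherwise let $p_j$ divide its segment in the same ratio as $p'_j$, so that $|p'_j-p_j|\le D\le C_0r$.

For (4), put $F_i=F(p_i,p'_i)$. Then $|F_i|\le C_0r\delta_i$ and $f_i^+\le F_i$, so we may assume that $r>0$ and $F_j>0$. By \eqref{fluxflight} and \eqref{fluxvertex}, for $j\le i\le l-2$,
\[
F_{i+1}-F_i\ge\frac\sigma4(\delta_i^2+\delta_{i+1}^2)\ge\frac{\sigma}{4C_0^2r^2}(F_i^2+F_{i+1}^2)\ge\frac{F_iF_{i+1}}{Ar^2}.
\]
All these $F_i$ are positive, and $1/F_i-1/F_{i+1}\ge1/(Ar^2)$. Summing gives $1/F_j\ge(l-j-1)/(Ar^2)$. The bound for $f_j^-$ follows by reversing both chains.
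\end{proof}

\begin{lemma}\label{coding}
\begin{enumerate}[label=(\arabic*)]
\item A point of $M_0$ is determined by its itinerary, and $h_\mu(T)<\infty$.
\item If the horizon is finite, there is $\theta<1$ such that two points of $M_0$ whose itineraries agree at the positions $|k|<N$ are within $C\theta^N$ of each other.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Two points with the same itinerary give taut chains for the same sequence $(B_j)$. Apply Lemma \ref{compare}(4) with $r=D$ and let $k\to-\infty$, $l\to\infty$. We get $f_j^+\le0\le f_j^-$, and \eqref{fluxvertex} gives $w_j=0$ for all $j$. So the partition into letters generates. It has finite entropy, because $\tau$ is integrable and only $O((1+t)^d)$ letters occur for flights of length at most $t$.

(2) The function $\tau$ is bounded, and there are $N_0$ and $a_1>0$ such that any $N_0$ consecutive collisions include one with $c_j\ge a_1$. Otherwise a limit of longer and longer, straighter and straighter pieces of trajectories would be a line missing the interiors of all scatterers.

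We may assume that $N$ is large. For $N_0\le i<N$, let $U(i)$ be the maximum of $|w_j|$ over the $j$ with $|j|\le i$ and $c_j\ge a_1$. Fix an integer $L_0\ge8A/(\kappa a_1)$. If $c_j\ge a_1$ and $|j|\le i-L_0-N_0-1$, apply Lemma \ref{compare}(4) between the first and the last vertices counted in $U(i)$. With \eqref{fluxvertex} it gives $\kappa a_1|w_j|^2\le2AU(i)^2/L_0$, so $|w_j|\le U(i)/2$. Therefore $r:=U(N_0+2)$ is exponentially small in $N$.

Now apply Lemma \ref{compare} between vertices $k\le-2$ and $l\ge2$ counted in $U(N_0+2)$. By (2), $\delta_0\le Cr$. By (4) and \eqref{fluxvertex}, $c_0|w_0|^2\le Cr^2$, and so $c_0|w_0|\le Cr$. By (2), (3) and the bound on $\tau$, the component $w_0^\perp$ of $w_0$ orthogonal to $v_0$ has length at most $Cr$. Finally, \eqref{convex} gives
\[
\kappa|w_0|^2\le|\ip{n(q_0)}{w_0}|\le\tfrac12c_0|w_0|+|w_0^\perp|\le Cr. \qedhere
\]
\end{proof}

\subsection{Near misses}

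Let $\Sigma$ be the compact manifold of pairs $(z,v)$, where $z\in\partial Q$ and $v$ is a unit vector tangent to $\partial Q$ at $z$. Call $(z,v)$ \textbf{simple} if the trajectory that passes straight through $z$ with velocity $v$ has infinitely many collisions in both directions and no other tangency.

\begin{lemma}\label{simple}
Lebesgue almost every point of $\Sigma$ is simple.
\end{lemma}

\begin{proof}
By symmetry it suffices to consider the future. If it is not as required, then after some number $k\ge0$ of transversal collisions the outgoing ray is tangent to a scatterer or meets no scatterer. In the second case the ray is not dense in the torus, so its direction lies in one of countably many hyperplanes. There are countably many choices for the first $k$ scatterers. We fix one. On the corresponding open subset of $\Sigma$ the outgoing line is a $C^1$ function of $(z,v)$.

Describe an infinitesimal variation of a trajectory by vectors $\delta q(t),\delta v(t)$ orthogonal to the velocity. In the space of oriented lines, the lines tangent to a scatterer form a hypersurface. It is the zero set of the signed distance to the scatterer, whose differential is $\ip{\delta q}{n}$, evaluated at the point of tangency. So all variations with $\delta q(0)=0$ and $\delta v(0)=\zeta\in v^\perp$ are tangent to $\Sigma$.

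The quantity $\ip{\delta q}{\delta v}$ grows at the rate $|\delta v|^2$ during a flight and does not decrease at a collision; this is the infinitesimal form of \eqref{fluxflight} and \eqref{fluxvertex}. Hence it is positive for $t>0$ and $\zeta\neq0$. The linear maps $\zeta\mapsto\delta q(t)$ and $\zeta\mapsto\delta v(t)$ are therefore isomorphisms onto the orthogonal complement of the velocity. By the first isomorphism, the signed distance from the outgoing line to a scatterer has nonzero differential on $\Sigma$ wherever the ray is tangent to that scatterer. By the second, the outgoing direction is a submersion to $S^{d-1}$. So both exceptional sets are null.
\end{proof}

Given $\Lambda\ge1$, $0<a\le a_0$, an integer $L\ge1$ and $\eps>0$, we define three subsets of $M_0$.
\begin{itemize}
\item $\cN=\{x: g(x)\le\Lambda\eps\}$ is the set of nearly singular flights.
\item $\cC\subset\cN$ is the set of \textbf{checkpoints}. A flight $x$ is a checkpoint if $b(x)\ge a$, if exactly one scatterer $B^*(x)$ other than $B_0,B_1$ is within $\Lambda\eps$ of it, and if $T^kx\notin\cN$ for $0<|k|\le L+1$.
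\item $\cS_0=\{x\in\cC: b(x)\ge a_0,\ \eps/2\le\rho(x)\le\eps\}$ is the set of candidates for an insertion.
\end{itemize}

\begin{lemma}\label{measure}
There are $C_1,\gamma,a_0>0$, depending only on the table, with the following properties.
\begin{enumerate}[label=(\arabic*)]
\item $\mu\{c\le r\}\le C_1r^2$ and $\mu\{g\le r\}\le C_1r$ for all $r>0$.
\item For every $\Lambda\ge1$ there is $a\in(0,a_0]$ such that, for every $L$ and all sufficiently small $\eps$,
\[
\mu(\cS_0)\ge\gamma\eps,\qquad \mu(\cN\setminus\cC)\le\gamma\eps/8 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The bound for $c$ follows from the formula for $\mu$.

A \textbf{pass} is a pair consisting of a flight and a scatterer $B\ne B_0,B_1$ at a distance $\varrho<\sigma/2$ from it. The point of the flight nearest to $B$ is interior, so it has the form $z+\varrho n(z)$ with $z\in\partial B$ and with the velocity $v$ orthogonal to $n(z)$. Up to null sets, this identifies the set of passes with $\Sigma\times(0,\sigma/2)$.

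Give the passes the product of $\mu$ and the counting measure. Both $M$ and the set of vectors $(z+\varrho n(z),v)$ are cross-sections of the flow. Hence this measure is a constant multiple of the invariant measure on oriented lines, which is $dv$ times Lebesgue measure on $v^\perp$. The projection of a scatterer to $v^\perp$ is a convex body with uniformly bounded curvatures. Let $\lambda$ be $dv$ times the surface measure on the boundary of this projection; it is a measure on $\Sigma$ with a positive continuous density. By Steiner's formula, for some constant $C_*$ the measure on passes lies between $C_*^{-1}\lambda\times d\varrho$ and $C_*\lambda\times d\varrho$. In particular $\mu\{\rho\le r\}\le Cr$, which completes (1).

For a simple point $(z,v)$, let $b(z,v)>0$ be the value of $b$ on the flight that passes straight through $z$. Fix such a point and $t\in(0,\Lambda]$, and let $x_\eps$ be the flight of the pass $(z,v,t\eps)$. As $\eps\to0$, the flights $T^kx_\eps$ with $|k|\le L+1$ converge to the flights of the tangent trajectory. All their collisions stay uniformly transversal, and all their distances to other scatterers stay bounded below, except for the distance $t\eps$. So, for small $\eps$, the flight $x_\eps$ satisfies the conditions defining $\cC$ if $b(z,v)>a$. It satisfies those defining $\cS_0$ if $b(z,v)>a_0$ and $t\in[1/2,1]$.

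Each flight in $\cS_0$ has exactly one pass with $\varrho\le\Lambda\eps$. Each flight in $\cN$, outside a set of measure $2C_1\Lambda^2\eps^2$, has at least one. Lemma \ref{simple} and Fatou's lemma now give
\[
\liminf_{\eps\to0}\frac{\mu(\cS_0)}\eps\ge\frac{\lambda\{b>a_0\}}{2C_*},\qquad
\limsup_{\eps\to0}\frac{\mu(\cN\setminus\cC)}\eps\le C_*\Lambda\,\lambda\{b\le a\}.
\]
Choose $a_0$ with $\lambda\{b>a_0\}\ge\lambda(\Sigma)/2$, put $\gamma=\lambda(\Sigma)/(8C_*)$, and choose $a\le a_0$ with $C_*\Lambda\,\lambda\{b\le a\}<\gamma/8$.
\end{proof}

\subsection{Inserting collisions}

We now fix the constants, in the following order. Put
\[
K=\frac{2}{\sqrt{\sigma\kappa a_0}},\qquad K_1=1+K+\frac4\sigma\Big(\frac1{a_0}+1+2D\Big),\qquad \Lambda=K_1+\frac{48K}\sigma .
\]
Take $a$ from Lemma \ref{measure}(2). Then choose $\eta\in(0,1/2)$ and $L$ so that
\begin{equation}\label{constants}
K\eta<\frac12,\qquad 4C_1\Lambda\eta\le\frac\gamma4,\qquad \frac{2A}{L}\le\frac{\kappa a\eta^2}{2}.
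\end{equation}
From now on only $\eps$ varies.

\begin{proposition}\label{insertion}
For all sufficiently small $\eps$ there is a Borel set $\cS\subset\cS_0$ with $\gamma\eps/2\le\mu(\cS)\le C_1\eps$ and with the following property. Let $x\in M_0$, and let $S$ be any subset of $\{k:T^kx\in\cS\}$. For each $k\in S$, insert the scatterer $B^*(T^kx)$ between $B_k$ and $B_{k+1}$. Then the resulting sequence is the sequence of scatterers hit by a regular trajectory. On this trajectory,
\begin{enumerate}[label=(\arabic*)]
\item $c'\le8\eps/\sigma$ at every inserted collision,
\item $c'_j\ge c_j/2$ at the collision corresponding to the $j$-th collision of $x$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1: the set $\cS$.} For $x\in\cC$ and $k\ne0$, let $\ell(x,k)$ be the number of $j$ with $T^jx\in\cC$ in the range $0<j\le k$ if $k>0$, and in the range $k\le j<0$ if $k<0$. Let $\cS$ consist of the $x\in\cS_0$ which visit $\cC$ infinitely often in both directions and satisfy
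\begin{equation}\label{good}
g(T^kx)>\Lambda\eps\,\eta^{\ell(x,k)}\qquad\text{for all }k\ne0 .
\end{equation}
The recurrence condition removes a null set.

Fix $\ell\ge0$ and consider the $x\in\cS_0$ for which \eqref{good} fails at some $k>0$ with $\ell(x,k)=\ell$. Send $x$ to $T^kx$ for the least such $k$. This map is injective, since $x$ is the $(\ell+1)$-st most recent checkpoint on the orbit of $T^kx$. It is piecewise a power of $T$, so it preserves measure. Its image lies in $\{g\le\Lambda\eps\eta^\ell\}$, and for $\ell=0$ it lies in $\cN\setminus\cC$. The case $k<0$ is symmetric. By Lemma \ref{measure} and \eqref{constants},
\[
\mu(\cS_0\setminus\cS)\le2\mu(\cN\setminus\cC)+2\sum_{\ell\ge1}C_1\Lambda\eps\eta^\ell\le\frac{\gamma\eps}4+\frac{\gamma\eps}4 .
\]
Since also $\cS\subset\{g\le\eps\}$, we get both bounds on $\mu(\cS)$.

\medskip
\textbf{Step 2: the flux across a checkpoint.} Let $S$ be nonempty, and take a taut chain for the enlarged sequence. Denote its vertices on the old scatterers by $q'_j$, and put $w_j=q'_j-q_j$. Let $S'\subset S$ be the set of indices at which the chain actually changes direction at the inserted vertex. At the other inserted vertices it goes straight, and we delete them. The chain stays taut.

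Call $i$ a checkpoint if $T^ix\in\cC$. Write $i^-<i<i^+$ for the neighbouring checkpoints, and put
\[
u_i=\max\{|w_i|,|w_{i+1}|\}\le D,\qquad r_i=\max\{u_{i^-},u_i,u_{i^+}\}.
\]
Consecutive checkpoints differ by at least $L+2$, and nothing is inserted between them. Apply Lemma \ref{compare}(4) from vertex $i+1$ to vertex $i^+$, and from vertex $i^-+1$ to vertex $i$. With \eqref{constants} we get
\begin{equation}\label{upper}
f_{i+1}^+-f_i^-\le\frac{2Ar_i^2}{L}\le\frac{\kappa a\eta^2r_i^2}{2}.
\end{equation}
If $i\notin S'$, the left side is at least $\kappa au_i^2$ by \eqref{fluxflight} and \eqref{fluxvertex}. So $u_i\le\eta r_i$.

Suppose that $i\in S'$. Let $z'\in\partial B^*$ be the inserted vertex, where $B^*=B^*(T^ix)$. Let $v'_-$ and $v'_+$ be the directions before and after it, and put $\delta_\pm=|v'_\pm-v_i|$. Then
\[
v'_+-v'_-=c'n(z'),\qquad 0<c'\le\delta_-+\delta_+ .
\]
Let $y\in[q_i,q_{i+1}]$ and $z\in B^*$ be nearest points, so that $|y-z|\le\eps$. Regard $y$ as a vertex of the old chain, matched with $z'$. The flux is then defined on both halves of the flight, and \eqref{fluxflight} holds on each. At the new vertex it changes by
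\[
c'\ip{n(z')}{z'-y}=c'\ip{n(z')}{z'-z}+c'\ip{n(z')}{z-y}\ge-\eps(\delta_-+\delta_+)\ge-\frac\sigma4(\delta_-^2+\delta_+^2)-\frac{2\eps^2}\sigma .
\]
The two new segments have length at least $\sigma$, so together they add at least $\frac\sigma2(\delta_-^2+\delta_+^2)$. The vertices $i$ and $i+1$ add at least $\kappa a_0u_i^2$, by \eqref{fluxvertex}. Comparing with \eqref{upper}, we obtain
\begin{equation}\label{bent}
\kappa a_0u_i^2+\frac\sigma4(\delta_-^2+\delta_+^2)\le\frac{2\eps^2}\sigma+\frac{\kappa a\eta^2r_i^2}{2}.
\end{equation}
In particular $u_i^2\le\frac12(K^2\eps^2+\eta^2r_i^2)$.

\medskip
\textbf{Step 3: decay.} In both cases $u_i\le\max\{K\eps\mathbf 1_{S'}(i),\ \eta r_i\}$. The sequence $(u_i)$ is bounded, so iterating this inequality gives
\begin{equation}\label{decay}
u_i\le K\eps\,\eta^{\,d_\cC(i,S')},
\end{equation}
where $d_\cC$ is the distance in the ordered set of checkpoints. The right side is $0$ if $S'$ is empty.

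It follows that $S'=S$. Indeed, if $i\in S\setminus S'$, then $u_i\le K\eta\eps<\eps/2$. The segment $[q'_i,q'_{i+1}]$ is then at distance less than $\eps/2$ from the old flight at every point. So it cannot contain a point of $B^*(T^ix)$, contrary to its construction.

For $i\in S$, substitute $r_i\le K\eps$ into \eqref{bent}. The right side is at most $4\eps^2/\sigma$, so
\begin{equation}\label{angles}
\delta_\pm\le4\eps/\sigma,\qquad 0<c'\le8\eps/\sigma .
\end{equation}
This is (1).

\medskip
\textbf{Step 4: flights without an insertion.} Let $k\notin S$. Choose $s\in S$ for which $\ell=\ell(T^sx,k-s)$ is smallest, and put $r=K\eps\eta^\ell$. If $k$ is a checkpoint, then $u_k\le r$ by \eqref{decay}. If $k$ lies between consecutive checkpoints $i$ and $i^+$, then $u_i,u_{i^+}\le r$. Either way, Lemma \ref{compare} applies to the $k$-th segment with this $r$. On the other hand, \eqref{good} for the point $T^sx$ gives $g(T^kx)>\Lambda r/K$. By the choice of $\Lambda$,
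\begin{equation}\label{margin}
r<\rho(T^kx),\qquad \delta_k\le\frac{12r}\sigma\le\frac14\min\{c_k,c_{k+1}\}.
\end{equation}
A point of a scatterer other than $B_k,B_{k+1}$ is at distance at least $\sigma>r$ from these two. By Lemma \ref{compare}(1) and \eqref{margin}, such a point cannot lie on $[q'_k,q'_{k+1}]$.

\medskip
\textbf{Step 5: flights with an insertion.} Let $i\in S$, and take $\eps\le1$ so small that $2K_1\eps<\sigma$ and $4\eps/\sigma\le a_0/4$. The segment $[q'_i,z']$ has length $t\le1/a_0+1+2D$. By \eqref{decay} and \eqref{angles}, each of its points is within $K_1\eps$ of the corresponding point of $[q_i,\tilde y]$, where $\tilde y=q_i+tv_i$.

The points of the line through the old flight that are within $K_1\eps$ of $B^*$ form an interval. It contains $y$ and $\tilde y$, but neither $q_i$ nor $q_{i+1}$. So $\tilde y$ lies on the old flight. All scatterers other than $B_i$, $B_{i+1}$, $B^*$ are at distance more than $\Lambda\eps\ge K_1\eps$ from that flight, and therefore miss $[q'_i,z']$.

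The distance to $B_{i+1}$ is convex along the old flight and vanishes at its end, so it is non-increasing. On $[q_i,\tilde y]$ it is thus at least $\dist(\tilde y,B_{i+1})\ge\sigma-K_1\eps>K_1\eps$. So $B_{i+1}$ misses $[q'_i,z']$ as well. The segment $[z',q'_{i+1}]$ is treated symmetrically.

Finally, by \eqref{margin} and \eqref{angles}, the incoming and the outgoing direction at an old vertex $j$ each change by at most $c_j/4$. Hence $c'_j\ge c_j/2>0$, which is (2). The new chain has a transversal reflection at every vertex and meets no other scatterers, so it is a regular trajectory.
\end{proof}

\subsection{The gain of entropy}

Fix $p\in(0,1)$, and write $H(p)=-p\log p-(1-p)\log(1-p)$. Choose $x$ according to $\mu$. Given $x$, choose $s=(s_k)\in\{0,1\}^\Z$ with independent coordinates, where $s_k=1$ with probability $p$ if $T^kx\in\cS$, and $s_k=0$ otherwise. The law $\hat\mu$ of $(x,s)$ is invariant under $T\times\text{shift}$. Put
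\[
\alpha=\int s_0\,d\hat\mu=p\,\mu(\cS).
\]
Let $Y=\{(x,s,e): e\in\{0,1\},\ e\le s_0\}$ be the tower over this system with roof $1+s_0$. By (E2) and (E1), its entropy satisfies
\begin{equation}\label{tower}
(1+\alpha)h(Y)=h_\mu(T)+\mu(\cS)H(p).
\end{equation}

Apply Proposition \ref{insertion} to $x$ and $S=\{k:s_k=1\}$. Let $\Phi(x,s,0)\in M_0$ be the collision of the new trajectory that corresponds to the $0$-th collision of $x$. If $s_0=1$, let $\Phi(x,s,1)$ be the inserted collision that follows it. By Lemma \ref{coding}(1), the itinerary map is a Borel injection, so it has a Borel inverse on its image. Hence $\Phi\colon Y\to M_0$ is well defined and Borel, and it intertwines the tower map with $T$. The image $\mu'$ of the normalized measure on $Y$ is a $T$-invariant probability measure on $M_0$.

\begin{proposition}\label{gain}
As $\eps\to0$,
\begin{align}
(1+\alpha)h_{\mu'}(T)&\ge h_\mu(T)+\mu(\cS)H(p)-O\big(\eps^2\log\tfrac1\eps\big),\label{entropy}\\
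(1+\alpha)\int\tau\,d\mu'&\le\bar\tau+2\eps\alpha .\label{length}
\end{align}
\end{proposition}

\begin{proof}
Let $P$ be the partition of $Y$ according to $e$. Its iterates tell us which collisions of the new trajectory were inserted. Deleting these from the itinerary recovers the itinerary of $x$, and hence $x$ and $s$. So $\Phi$ and the iterates of $P$ generate. By (E2),
\[
h(Y)\le h_{\mu'}(T)+H\big(P\mid\{G,Y\setminus G\}\big),\qquad G=\{c\circ\Phi\le8\eps/\sigma\}.
\]
We measure subsets of $Y$ before normalization, so that the total mass is $1+\alpha$. By Proposition \ref{insertion}(1), the level $e=1$ lies in $G$, and it has mass $\alpha$. By Proposition \ref{insertion}(2), the part of the level $e=0$ that lies in $G$ has mass
\[
\beta\le\mu\{c\le16\eps/\sigma\}=O(\eps^2).
\]
Consequently
\[
(1+\alpha)H\big(P\mid\{G,Y\setminus G\}\big)=\alpha\log\frac{\alpha+\beta}\alpha+\beta\log\frac{\alpha+\beta}\beta\le\beta+\beta\log\frac2\beta=O\big(\eps^2\log\tfrac1\eps\big).
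\]
Together with \eqref{tower}, this gives \eqref{entropy}.

For \eqref{length}, consider the new trajectory between $q'_0$ and $q'_N$. Its length has $\hat\mu$-integral $N(1+\alpha)\int\tau\,d\mu'$. It is shortest among the chains with the same scatterers and endpoints. Compare it with the chain that uses the old vertices $q_1,\dots,q_{N-1}$ and, on each inserted scatterer, the point nearest to the old flight. The length of that chain is at most
\[
2D+\sum_{k=0}^{N-1}\big(\tau(T^kx)+2\eps s_k\big).
\]
Integrate, divide by $N$, and let $N\to\infty$.
\end{proof}

\subsubsection{The collision map}

\begin{proof}[Proof of Theorem \ref{potentials}]
If $s_k=0$ for all $|k|<N$, then the itineraries of $x$ and $\Phi(x,s,0)$ agree at these positions. Hence
\[
|\varphi(\Phi(x,s,0))-\varphi(x)|\le\sum_{k\in\Z}s_k\var_{|k|}\varphi .
\]
Put $C_\varphi=\sup|\varphi|+\sum_{k\in\Z}\var_{|k|}\varphi$. Integrating, and adding the contribution of the level $e=1$, we get
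\[
(1+\alpha)\int\varphi\,d\mu'\ge\int\varphi\,d\mu-C_\varphi\alpha .
\]
Write $\Pi(\nu)=h_\nu(T)+\int\varphi\,d\nu$. The number $\Pi(\mu)$ is finite by Lemma \ref{coding}(1). By \eqref{entropy},
\[
(1+\alpha)\big(\Pi(\mu')-\Pi(\mu)\big)\ge\mu(\cS)\Big(H(p)-p\big(C_\varphi+\Pi(\mu)\big)\Big)-O\big(\eps^2\log\tfrac1\eps\big).
\]
Since $H(p)>p\log(1/p)$, we can fix $p$ so small that the factor after $\mu(\cS)$ is positive. As $\mu(\cS)\ge\gamma\eps/2$, the right side is then positive for small $\eps$.

If the horizon is finite, Lemma \ref{coding}(2) shows that $\var_N\varphi$ decays exponentially for every H\"older function $\varphi$ on $M$.
\end{proof}

\subsubsection{The flow}

\begin{proof}[Proof of Theorem \ref{main}]
The inequality for $T$ is Theorem \ref{potentials} with $\varphi=0$.

For the flow, take $p=1/2$. By \eqref{length}, $\tau$ is $\mu'$-integrable. So the normalized suspension $m'$ of $\mu'$ is a flow-invariant probability measure carried by regular trajectories. We have $\alpha\le C_1\eps$ and $\mu(\cS)\ge\gamma\eps/2$. By (E1) and Proposition \ref{gain},
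\[
h_{m'}(\Psi^1)=\frac{h_{\mu'}(T)}{\int\tau\,d\mu'}\ge\frac{h_\mu(T)+\frac12\gamma\eps\log2-O\big(\eps^2\log\frac1\eps\big)}{\bar\tau+2C_1\eps^2}.
\]
For small $\eps$ this exceeds $h_\mu(T)/\bar\tau=h_m(\Psi^1)$.
\end{proof}

\end{document}
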